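\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\cA{\mathcal A}
\def\cJ{\mathcal J}
\def\cG{\mathcal G}
\def\Id{{\rm Id}}
\def\proj{{\rm Proj}}
\def\tr{{\rm tr}\,}
\def\Var{{\rm Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The optimal rate in Dvoretzky's theorem for measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $k\geq 3$. We prove that every random vector with a density in $\RR^n$ has a $k$-dimensional marginal whose Kolmogorov distance from a spherically symmetric distribution is at most $n^{-1/2-1/(2k)}$, up to a power of $\log n$. The exponent cannot be improved. It is beyond the reach of Gaussian random projections, which in general give only $n^{-1/2}$. Equivalently, the dimension needed for accuracy $\eps$ is $\eps^{-2k/(k+1)}$, up to logarithmic factors.
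\end{abstract}

\section{Introduction}

Let $X$ be distributed uniformly on the standard basis of $\RR^n$. A linear map $T:\RR^n\to\RR^k$ may send the basis vectors to any $n$ points, so the marginal $TX$ is an arbitrary empirical measure with $n$ atoms. Let us compare it with a standard Gaussian vector $\Gamma$ in $\RR^k$, using the Kolmogorov distance
$$ d_K(Y,Z)=\sup_H\,|\PP(Y\in H)-\PP(Z\in H)|, $$
where $H$ ranges over all affine half-spaces. If $T$ is a Gaussian random matrix, then $d_K(TX,\Gamma)$ is typically of order $n^{-1/2}$. Carefully placed points do better. Geometric discrepancy theory provides $n$ points for which the distance is at most $n^{-1/2-1/(2k)}$, up to a logarithmic factor \cite{MWW,Mat}.

\medskip
For a general random vector in $\RR^n$, the pieces of the mass cannot be moved independently of one another, and there are only $kn$ parameters with which to control all of them. We show that the same rate is attained nevertheless. Since no moment or concentration assumption is made, the Gaussian has to be replaced by a mixture of its dilates.

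\begin{theorem}\label{thm_main}
Let $n\geq k\geq 3$ and let $X$ be a random vector with a density in $\RR^n$. Then there exist a linear map $T:\RR^n\to\RR^k$ of rank $k$ and a random variable $R>0$, independent of $\Gamma$, such that
$$ d_K(TX,R\,\Gamma)\leq C(\log n)^C\; n^{-\frac12-\frac1{2k}}, $$
where $C>0$ depends only on $k$.
\end{theorem}

Thus all the random variables $\langle X,T^*\theta\rangle$, for $\theta\in S^{k-1}$, have nearly the same distribution, just as in Dvoretzky's theorem all unit vectors of a suitable subspace have nearly the same norm. The exponent is optimal, even if one asks only for an even marginal.

\begin{theorem}\label{thm_lower}
Let $k\geq 1$ and $n\geq C$. There is a random vector $X$ with a density in $\RR^n$ such that for every linear map $T:\RR^n\to\RR^k$ of rank $k$,
$$ d_K(TX,-TX)\geq c\,(n\log n)^{-\frac12-\frac1{2k}}. $$
Here $c,C>0$ depend only on $k$.
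\end{theorem}

If $Z$ is spherically symmetric then $d_K(TX,-TX)\leq 2d_K(TX,Z)$. Hence for $k \geq 3$, the least dimension which guarantees a $k$-dimensional marginal within distance $\eps$ of a spherically symmetric law is $\eps^{-2k/(k+1)}$, up to powers of $\log(1/\eps)$.

\medskip
The existence of nearly radial marginals was suggested by Gromov \cite[Section 1.2.F]{Gr}. As reported in \cite{K10}, he had a topological proof for $k=1,2$. Klartag \cite{K10} proved the statement for all $k$, with a notion of $\eps$-radiality based on the transportation distance, whenever $n\geq (C/\eps)^{Ck}$. He asked for the best exponent, for that notion or for others. Theorems \ref{thm_main} and \ref{thm_lower} answer this question for the Kolmogorov distance when $k\geq3$. In \cite{K17}, which is our starting point, Klartag found a single direction with a Gaussian lower bound on the tails, of optimal length. That result concerns very small probabilities, and is complementary to ours.

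The proof in \cite{K10} puts $X$ in a good position and then projects at random. Typical marginals have been studied extensively, beginning with Sudakov \cite{Su} and Diaconis and Freedman \cite{DF}; see also \cite{Me,BCG}. Under additional hypotheses they can beat the rate $n^{-1/2}$; see \cite{BCG}, and \cite{K26} for the log-concave case. In general they cannot, as the opening example shows. The recent polynomial bound in Dvoretzky's theorem for convex bodies, due to Klartag and Moshe \cite{KM}, also abandons the uniform distribution on the Grassmannian, by a different construction.

\medskip
As in \cite{K10,K17}, the density serves only to keep the mass away from small subspaces. Theorem \ref{thm_main} is a special case of the following:

\begin{theorem}\label{thm_general}
Let $k\geq3$ and $D\geq 3$. Let $X$ be a random vector in a finite-dimensional linear space, with $\PP(X\in E)\leq \dim(E)/D$ for every linear subspace $E$. Then there exist a linear map $T$ into $\RR^k$ and a random variable $R>0$, independent of $\Gamma$, with
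$$ d_K(TX,R\,\Gamma)\leq C(\log D)^C D^{-\frac12-\frac1{2k}}, $$
where $C>0$ depends only on $k$.
\end{theorem}

From now on $c,C$ denote positive constants that depend only on $k$ and may vary from line to line. We write $\ell=\log n$, and $A\lesssim B$ means $A\leq C\ell^CB$. A quantity is {\it negligible} if its absolute value is at most $Ce^{-c\ell^2}$. An event holds {\it with high probability} (w.h.p.) if its complement has negligible probability. For a random variable $Y\geq 0$ and a number $y$ we write
$$ Y\prec y\qquad\text{if}\qquad \|Y\|_{L^q}\leq (Cq\ell)^C\,y\quad\text{for all } q\geq1. $$
This relation is preserved under sums, products, conditional expectations, integration over a parameter, and maxima of at most $n^C$ variables. Taking $q=\ell^2$ shows that it implies $Y\lesssim y$ w.h.p. We use $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms and $\|\cdot\|$ for the operator norm. Inequalities between Hermitian matrices are in the sense of quadratic forms, and $\Phi$ is the standard normal distribution function.

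\section{Proof strategy}

Most of the paper is occupied by the proof of the following proposition.

\begin{proposition}\label{prop_main}
Let $k\geq3$, $n\geq2$, and let $X$ be a random vector in $\RR^n$ with $\PP(X=0)=0$ and
\begin{equation}\label{eq_iso}
\EE\left\langle \frac{X}{|X|},v\right\rangle^2\leq\frac2n\qquad\text{for all } v\in S^{n-1}.
\end{equation}
Then some linear map $T:\RR^n\to\RR^k$ satisfies $d_K(TX,|X|\,\Gamma)\lesssim n^{-1/2-1/(2k)}$, where $\Gamma$ is independent of $X$.
\end{proposition}

For example, every isotropic random vector on the sphere $\sqrt n S^{n-1}$ has a marginal that is Gaussian to this accuracy.

Let us describe the argument. Set $\delta=n^{-1/k}$, so that the desired error is $\sqrt{\delta/n}$. A Gaussian matrix is the endpoint of a Brownian motion $(B_t)_{0\leq t\leq1}$ in the space of $k\times n$ matrices. The conditional expectation, given $B_t$, of the mass of a half-space is a martingale. With $s=\sqrt{1-t}$, it is driven by the noise in a certain direction $V\in\RR^n$, and each dyadic range of $s$ contributes a variance of at most about $s/n$. We can afford the range $s\leq\delta$. For larger $s$ we replace $dB_t$ by $dB_t\,S_t^{1/2}$, where the $n\times n$ matrix $S_t$ should have two properties:
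\begin{enumerate}
\item[(i)] It nearly annihilates the directions $V$ of all half-spaces.
\item[(ii)] For $x=X/|X|$, the number $\langle S_tx,x\rangle$ is very close to one.
\end{enumerate}
The first property reduces the fluctuations, and the second prevents a drift.

Property (i) alone can be achieved with $S_t=\Id-P$, where $P$ is a regularized projection. Suppressing the noise in dangerous directions is the idea of Lovett and Meka \cite{LM} in discrepancy theory, and it was used by Klartag \cite{K18} within Eldan's stochastic localization. Here, however, this choice violates (ii). We therefore express $P$ as a double integral over pairs of directions $(y,y')$, and delete the pairs with $|\langle y,y'\rangle|>1/2$. The deleted part has a small operator norm, so (i) survives. The quadratic form of the remaining part oscillates, and is small enough for (ii). In the opening example this amounts to deleting the diagonal of $P$, which recalls the unit diagonal in Bansal's semidefinite program \cite{Ba}.

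We compute $S_t$ from $B_t$ and not from the modified process, so all estimates on $S_t$ are Gaussian computations. They are carried out in Sections \ref{sec_trig}--\ref{sec_pairs}, after some preparation in Section \ref{sec_prelim}. The two processes turn out to stay close enough for these estimates to be used, as shown in Section \ref{sec_proof}. The theorems are proved in Section \ref{sec_final}.

\section{Gaussian images of a spread-out measure}\label{sec_prelim}

We begin the proof of Proposition \ref{prop_main}, and may assume that $n$ exceeds a constant depending on $k$. Let $M\in[n^4,2n^4)$ be a power of two, and draw $M$ independent copies of $X$. By the Vapnik--Chervonenkis theorem \cite[Section 8.3]{Ve} and Chebyshev's inequality, the following hold together with positive probability. The sample reproduces the probabilities of all half-spaces in $\RR^n$, and the distribution function of $|X|$, up to $Cn^{-3/2}$. It also reproduces the second moment matrix of $X/|X|$ up to $1/n$ in operator norm. Since $\PP(|X|\Gamma_1>b)=\EE\,\Phi(-b/|X|)$ is the expectation of a monotone function of $|X|$, we may replace $X$ by the sample.

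Thus $X=r_x\,x$, where $r_x>0$ and $x$ is distributed according to the uniform measure $\mu$ on a list $\Omega$ of $M$ unit vectors (repetitions are allowed), with
\begin{equation}\label{eq_frame}
\int\langle x,v\rangle^2d\mu(x)\leq\frac{3|v|^2}{n}\qquad(v\in\RR^n).
\end{equation}
By duality and by Markov's inequality, for every function $h$ with values in a real or complex Euclidean space, every subspace $E \subseteq \RR^n$ and every $a>0$,
\begin{equation}\label{eq_dual}
\left|\int h(x)\otimes x\,d\mu(x)\right|^2\leq\frac3n\int|h|^2d\mu,\qquad
\mu\big(|\proj_Ex|\geq a\big)\leq\frac{3\dim (E)}{a^2n}.
\end{equation}

We need the following form of the Brascamp--Lieb inequality \cite[Theorem 1]{CDP}. If $Y_1,\dots,Y_M$ are jointly Gaussian and centered in $\RR^k$, each with identity covariance, and their joint covariance matrix is at most $p\cdot\Id$, then $\EE\prod g_i(Y_i)\leq\prod(\EE g_i(Y_i)^p)^{1/p}$ for all non-negative measurable $g_i$.

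\begin{lemma}\label{lem_BL}
Let $G$ be a standard Gaussian $k\times n$ matrix and let $f_x:\RR^k\to\RR$, for $x\in\Omega$, be bounded and measurable. Set $F=\int f_x(Gx)\,d\mu(x)$ and $v=\int\Var f_x(\Gamma)\,d\mu(x)$. Then $\Var (F)\leq3v/n$. If $0\leq f_x\leq1$, then for $u>0$, with probability at least $1-2e^{-u}$,
$$ |F-\EE F|\leq C\sqrt{vu/n}+Cu/n,\qquad\text{and consequently}\qquad F\leq2\EE F+Cu/n. $$
\end{lemma}

\begin{proof}
By (\ref{eq_frame}), the inequality above applies to $(Gx)_{x\in\Omega}$ with $p=3M/n$. It gives, for $\lambda\in\RR$,
$$ \log\EE e^{\frac n3\lambda(F-\EE F)}\leq\frac n3\int\log\EE e^{\lambda(f_x(\Gamma)-\EE f_x(\Gamma))}d\mu(x). $$
Letting $\lambda\to0$ proves the variance bound. If $0\leq f_x\leq1$ and $|\lambda|\leq1$, the right-hand side is at most $n\lambda^2v/3$. The rest follows from Markov's inequality and from $v\leq\EE F$.
\end{proof}

Let $\cA$ be the set of pairs $\alpha=(\theta,b)$, where $\theta$ belongs to a fixed $n^{-3}$-net of $S^{k-1}$ of size at most $n^C$, and $b$ is one of the $n-1$ numbers for which $\PP(|X|\Gamma_1>b)\in\{1/n,\dots,(n-1)/n\}$. Put
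$$ \delta=n^{-1/k},\qquad t_*=1-\delta^2,\qquad s=s(t)=\sqrt{1-t}\in[\delta,1]\quad\text{for } 0\leq t\leq t_*. $$
For $\alpha\in\cA$, $y\in\RR^k$ and a $k\times n$ matrix $T$, define
$$ u_\alpha(t,x,y)=\frac{\langle\theta,y\rangle-b/r_x}{s},\qquad V_\alpha(t,T)=\int\Phi'\big(u_\alpha(t,x,Tx)\big)\,x\,d\mu(x)\in\RR^n. $$
Let $(B_t)$ be a standard Brownian motion in the space of $k\times n$ matrices. The next three sections prove:

\begin{proposition}\label{prop_cov}
For $0\leq t\leq t_*$ there is a real symmetric matrix $0\leq S_t\leq2\,\Id$, a Borel function of $(t,B_t)$, with the following properties.
\begin{enumerate}
\item[(i)] W.h.p., $\langle S_tV_\alpha(t,B_t),V_\alpha(t,B_t)\rangle\lesssim\delta/n$ for all $\alpha\in\cA$.
\item[(ii)] $|\langle S_tx,x\rangle-1|\leq e_1(x)+e_2(x)$ for $x\in\Omega$, where $e_1,e_2\geq0$ satisfy
$$ \EE\int e_1^2\,d\mu\lesssim\frac{\delta}{ns},\qquad\EE\int e_2\,d\mu\lesssim\frac1{n\delta}. $$
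\item[(iii)] $|(S_t^{1/2}-\Id)x|^2\prec\delta^2/s^2+\delta^2\lambda_t(x)$ for $x\in\Omega$, where $\lambda_t\geq0$ is non-random and $\int\lambda_t\,d\mu\lesssim1$.
\end{enumerate}
\end{proposition}

\section{Trigonometric approximation}\label{sec_trig}

Until the end of Section \ref{sec_pairs} the time $t$ is fixed, and we abbreviate
$$ B=B_t,\qquad\kappa=\delta/s\leq1,\qquad m=s^{-k}=n\kappa^k. $$
The radii $r_x$ may range over many scales, so we organize $\Omega$ into {\it blocks} of two kinds. Each block $I$ carries a function $a=a_{I,x}\in[1,2]$, defined for $x\in I$.
\begin{enumerate}
\item[(a)] The non-empty sets $\{x\,;\,2^q\leq r_x<2^{q+1}\}$ for $q\in\ZZ$, with $a=2^{-q}r_x$.
\item[(b)] The dyadic intervals of the list $\Omega$, enumerated by increasing $r_x$, with $a=1$.
\end{enumerate}
There are at most $3M$ blocks, and each $x$ lies in at most $C\ell$ of them. Let $\cJ$ consist of all pairs $j=(I,\xi)$, where $I$ is a block and $\xi\in\frac{\pi}{6\ell}\ZZ^k$ satisfies $|\xi|\leq\ell/s$. Set
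$$ \varphi_j(x,y)=1_{\{x\in I\}}\;a\,e^{-(a^2-1)s^2|\xi|^2/2}\;e^{ia\langle\xi,y\rangle}\qquad(x\in\Omega,\ y\in\RR^k). $$
Write $\varphi=(\varphi_j)_{j\in\cJ}$, and $f_\gamma=\sum_j\gamma_j\varphi_j$ for $\gamma\in\CC^{\cJ}$. We call $j$ {\it active} at $x$ if $x\in I$. Then $\#(\cJ)\leq n^C$, the number of indices active at a given $x$ is $\lesssim m$, and $|\varphi|^2\lesssim m$. We call $j$ {\it low} if $|\xi|<4\ell$ and {\it high} otherwise. High indices exist only if $s\leq1/4$, and then $t\geq15/16$.

\begin{lemma}\label{lem_approx}
For each $\alpha\in\cA$ there is $\gamma\in\CC^{\cJ}$ with $|\gamma|^2\lesssim s$ such that
$$ |\Phi'(u_\alpha(t,x,y))-f_\gamma(x,y)|\leq C/n\qquad\text{for all } x\in\Omega,\ |y|\leq\ell. $$
\end{lemma}

\begin{proof}
Fix $b'\in\RR$ and let $h(Y)=\Phi'((\langle\theta,Y\rangle-b')/s)$ for $Y \in \RR^k$. Let $\chi$ be the convolution of the indicator of $[-4\ell,4\ell]^k$ with the standard Gaussian density, and let $H$ be the sum of the translates of $\chi h$ by $12\ell\,\ZZ^k$. Then $0\leq H\leq1$, the integral of $H$ over a period is $\lesssim s$, and $H-h$ is negligible on $[-3\ell,3\ell]^k$. The Fourier coefficients $c_\xi$ of $H$ thus satisfy $\sum|c_\xi|^2\lesssim s$. Since $|\hat\chi(\xi)|\leq(8\ell)^ke^{-|\xi|^2/2}$, they also satisfy
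$$ |c_\xi|\leq s\int_\RR e^{-|\xi-u\theta|^2/2-s^2u^2/2}\,du\leq Cs\,e^{-s^2|\xi|^2/8}. $$
Hence the sum of $|c_\xi|$ over $|\xi|>\ell/s$ is negligible. For $a\in[1,2]$,
$$ \Phi'\left(\frac{\langle\theta,y\rangle-b'/a}{s}\right)=a\,\EE\,h\big(ay+s\sqrt{a^2-1}\,\Gamma\big). $$
When $|y|\leq\ell$ we may replace $h$ by $H$ here, with a negligible error. So up to a negligible error the left-hand side equals
\begin{equation}\label{eq_exp}
\sum_{|\xi|\leq\ell/s}c_\xi\,a\,e^{-(a^2-1)s^2|\xi|^2/2}e^{ia\langle\xi,y\rangle}.
\end{equation}

If $b=0$, use (\ref{eq_exp}) with $b'=0$ on the block $\Omega$, which is of kind (b). Otherwise choose the largest $q_-$ with $2^{q_-}\leq|b|/(2\ell)$ and the smallest $q_+$ with $2^{q_+}\geq n^2|b|$. Where $r_x<2^{q_-}$, the function $\Phi'(u_\alpha)$ is negligible. The set $\{2^{q_-}\leq r_x<2^{q_+}\}$ is a disjoint union of at most $C\ell$ blocks of kind (a), and on each of them we use (\ref{eq_exp}) with $b'=2^{-q}b$. The set $\{r_x\geq2^{q_+}\}$ is a disjoint union of at most $C\ell$ blocks of kind (b). On these we use (\ref{eq_exp}) with $b'=0$, at the cost of an error $C/(n^2s)\leq C/n$.
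\end{proof}

Below, $\nabla$ is the gradient in $y$, and $m_\rho=\max\{\rho,s\}^{-k}$ for $0\leq\rho\leq1$.

\begin{lemma}\label{lem_bessel}
For all $x\in\Omega$, $y\in\RR^k$, $0\leq\rho\leq1$ and $\gamma\in\CC^\cJ$,
\begin{equation}\label{eq_smooth}
\EE\,\big(|f_\gamma|^2+s^2|\nabla f_\gamma|^2\big)(x,y+\rho\Gamma)\lesssim m_\rho|\gamma|^2.
\end{equation}
Moreover, there is a random variable $\beta\prec1$ such that for all $\gamma \in \CC^{\cJ}$,
\begin{equation}\label{eq_bessel}
\int\big(|f_\gamma|^2+s^2|\nabla f_\gamma|^2\big)(x,Bx)\,d\mu(x)\leq\beta|\gamma|^2.
\end{equation}
\end{lemma}

\begin{proof}
Since each $x$ lies in at most $C\ell$ blocks, we may assume that $\gamma$ is supported on a single block $I$. A derivative multiplies the coefficients by at most $2\ell/s$, so it suffices to treat $|f_\gamma|^2$. On $I$ we have $f_\gamma(x,y)=g(a,ay)$, where $g(a,\cdot)$ is a trigonometric polynomial on the torus $(\RR/12\ell\ZZ)^k$.

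For $\rho\leq s$, inequality (\ref{eq_smooth}) follows from $|\varphi|^2\lesssim m$. For $\rho\geq s$ it follows from Parseval's identity, as the density of $a(y+\rho\Gamma)$ on the torus is at most $C\rho^{-k}$.

If $t<1/2$ then $m\leq C$, and (\ref{eq_bessel}) follows from the pointwise bound. Let $t\geq1/2$, and divide the torus into equal cubes $Q$ with side length in $[s/2,s]$. Applying $\partial_a$ or $s\nabla$ to $g$ a bounded number of times multiplies its coefficients by factors $\lesssim1$. The Sobolev inequality on the sets $[1,2]\times Q$, followed by Parseval's identity, therefore gives
$$ \sum_Q\,\sup_{[1,2]\times Q}|g|^2\lesssim s^{-k}|\gamma|^2. $$
The density of $aBx$ on the torus is at most $C$, and $s^k\geq1/n$. By Lemma \ref{lem_BL},
$$ \max_{I,Q}\ \mu\big(\{x\in I\,;\,a_{I,x}Bx\in Q\}\big)\prec s^k. $$
The last two estimates imply (\ref{eq_bessel}).
\end{proof}

\section{Concentration of the Gram matrix}\label{sec_gram}

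Define a random operator $J:\CC^\cJ\to\CC^n$, its Gram matrix $\Sigma$, and vectors $\zeta(x)\in\CC^\cJ$ by
$$ J\gamma=\int f_\gamma(x,Bx)\,x\,d\mu(x),\qquad\Sigma=J^*J,\qquad\zeta(x)=J^*x=\int\overline{\varphi(y,By)}\,\langle x,y\rangle\,d\mu(y). $$
By (\ref{eq_dual}) and (\ref{eq_bessel}),
\begin{equation}\label{eq_J}
|J\gamma|^2\leq3\beta|\gamma|^2/n.
\end{equation}
Let $\zeta_l(x)$ and $\zeta_h(x)$ be the low and high parts of $\zeta(x)$, and set $\lambda_t(x)=n^2|\EE\zeta(x)|^2$. For $0\leq t'\leq t$ we write $\EE_{t'}$ for the conditional expectation given $B_{t'}$, and $\rho=\sqrt{t-t'}$.

\begin{lemma}\label{lem_zeta}
We have $\int\lambda_t\,d\mu\lesssim1$, and for $x\in\Omega$,
\begin{equation}\label{eq_zeta}
|\zeta_l(x)|^2\prec\frac{1+\lambda_t(x)}{n^2},\qquad|\zeta_h(x)|^2\prec\frac m{n^2}.
\end{equation}
Furthermore, for each $t'$ there is a random variable $\beta_{t'}\prec1$ such that for all $x\in\Omega$,
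\begin{equation}\label{eq_zeta2}
\|\EE_{t'}\,\zeta(x)\zeta(x)^*\|\leq\frac{\beta_{t'}\,m_\rho+2\lambda_t(x)}{n^2}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\EE_{t'}\varphi_j(y,By)=e^{-a^2\rho^2|\xi|^2/2}\varphi_j(y,B_{t'}y)$. Taking $t'=0$, we see that $\EE\zeta_h(x)$ is negligible and that $|\EE\varphi(y,By)|^2\lesssim1$; for $t<1/2$ the latter holds because $m\leq C$. By (\ref{eq_frame}) and (\ref{eq_dual}),
$$ \int|\EE\zeta(x)|^2d\mu(x)\leq\frac3n\,|\EE J|^2\leq\frac9{n^2}\int|\EE\varphi(y,By)|^2d\mu(y)\lesssim\frac1{n^2}. $$

The process $t'\mapsto\EE_{t'}\zeta(x)$ is a continuous martingale. By (\ref{eq_dual}), its quadratic variation, summed over the coordinates, grows at a rate of at most
$$ \frac Cn\int\langle x,y\rangle^2\sum_{j\text{ active at }y}a^2|\xi|^2e^{-a^2\rho^2|\xi|^2}\,d\mu(y). $$
Integrating in time turns each summand into at most $e^{-\rho^2|\xi|^2}$, and the sum of these is $\lesssim m_\rho$. So the quadratic variation at time $t'$ is $\lesssim m_\rho/n^2$, surely. For the low coordinates alone it is $\lesssim1/n^2$. The Burkholder--Davis--Gundy inequality, which is dimension-free for vector-valued continuous martingales, now yields (\ref{eq_zeta}), as well as
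$$ \max_{x\in\Omega}|\EE_{t'}\zeta(x)-\EE\zeta(x)|^2\prec m_\rho/n^2. $$
Finally, apply the variance bound of Lemma \ref{lem_BL} to the increment $B-B_{t'}$, treating real and imaginary parts separately. By (\ref{eq_smooth}) and (\ref{eq_frame}), for a unit vector $\gamma$ the conditional variance of $\langle\zeta(x),\gamma\rangle$ is at most
$$ \frac3n\int\langle x,y\rangle^2\,\EE_{t'}|f_\gamma(y,By)|^2d\mu(y)\lesssim\frac{m_\rho}{n^2}. $$
The last two estimates give (\ref{eq_zeta2}).
\end{proof}

\begin{lemma}\label{lem_gram}
$\|\Sigma-\EE\Sigma\|\prec\kappa^{k/2}/n$.
\end{lemma}

\begin{proof}
Let $\partial_{e,i}$ denote differentiation with respect to the $(e,i)$ entry of $B$. The Hermitian martingale $Y_{t'}=\EE_{t'}\Sigma-\EE\Sigma$ satisfies $dY_{t'}=\sum_{e,i}(\EE_{t'}\partial_{e,i}\Sigma)\,(dB_{t'})_{e,i}$. Set $H_{t'}=\sum_{e,i}(\EE_{t'}\partial_{e,i}\Sigma)^2$. For a unit vector $\gamma$,
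$$ (\partial_{e,i}\Sigma)\gamma=\int x_i\,\Big[\partial_ef_\gamma\cdot\zeta(x)+\langle J\gamma,x\rangle\cdot\overline{\partial_e\varphi}\Big]\,d\mu(x), $$
where $\partial_e$ is the derivative in $y_e$, evaluated at $(x,Bx)$. We sum over $i$ using (\ref{eq_dual}), and apply the inequality $|\EE(\eta W)|^2\leq\EE|\eta|^2\cdot\|\EE WW^*\|$, valid for a random scalar $\eta$ and a random vector $W$. This gives
$$ \langle H_{t'}\gamma,\gamma\rangle\leq\frac6n\sum_e\int\Big[\EE_{t'}|\partial_ef_\gamma|^2\,\|\EE_{t'}\zeta(x)\zeta(x)^*\|+\EE_{t'}|\langle J\gamma,x\rangle|^2\,\|\EE_{t'}\partial_e\varphi\,\partial_e\varphi^*\|\Big]d\mu(x). $$
Insert (\ref{eq_zeta2}) in the first term. Estimate the part containing $\beta_{t'}$ by (\ref{eq_bessel}), and the part containing $\lambda_t$ by (\ref{eq_smooth}) and $\int\lambda_t\,d\mu\lesssim1$. In the second term, the operator norm is $\lesssim m_\rho/s^2$ by (\ref{eq_smooth}), while $\int|\langle J\gamma,x\rangle|^2d\mu\leq9\beta/n^2$ by (\ref{eq_frame}) and (\ref{eq_J}). All these bounds are uniform in $\gamma$, so
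$$ \|H_{t'}\|\lesssim\frac{m_\rho}{s^2n^3}\,(1+\beta_{t'})(1+\EE_{t'}\beta),\qquad\text{and hence}\qquad\|H_{t'}\|\prec\frac{m_\rho}{s^2n^3}. $$

We conclude with the usual moment argument for matrix martingales. For Hermitian $Y,A$ and integers $i,i'\geq 0$ with even sum, we have $\tr(Y^iAY^{i'}A)\leq\tr(Y^{i+i'}A^2)$; this is Young's inequality in an eigenbasis of $Y$. For an integer $q\geq\ell$ set $F(t')=\EE\,\tr Y_{t'}^{2q}$. It\^o's formula and H\"older's inequality give
$$ F'\leq q(2q-1)\,\EE\big[\|H_{t'}\|\,\tr Y_{t'}^{2q-2}\big]\leq q(2q-1)\,\#(\cJ)^{1/q}\,\big\|\,\|H_{t'}\|\,\big\|_{L^q}\,F^{1-1/q}. $$
Since $\#(\cJ)^{1/q}\leq C$, it follows that $F(t)^{1/q}\leq Cq\int_0^t\big\|\,\|H_{t'}\|\,\big\|_{L^q}\,dt'$. As $k\geq3$, we have $\int_0^tm_\rho\,dt'\leq Cs^{2-k}$. Therefore $\|Y_t\|^2\prec m/n^3=\kappa^k/n^2$.
\end{proof}

\section{Separated pairs}\label{sec_pairs}

Since $\kappa^{k/2}\leq\kappa$, Lemma \ref{lem_gram} allows us to fix $\tau=C\ell^C\kappa/n\geq\kappa/n$ such that
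\begin{equation}\label{eq_tau}
\|\Sigma-\EE\Sigma\|\leq\tau\qquad\text{w.h.p.}
\end{equation}
Define
$$ L=(\EE\Sigma+\tau\,\Id)^{-1},\qquad P=JLJ^*. $$
The matrix $L$ is non-random and $\|L\|\leq1/\tau$. The contribution of the pairs of high indices to $P$ is $\iint K(y,y')\,y\otimes y'\,d\mu(y)d\mu(y')$, where
$$ K(y,y')=\sum_{j,j'\text{ high}}L_{jj'}\,\varphi_j(y,By)\,\overline{\varphi_{j'}(y',By')},\qquad|K|\lesssim m/\tau. $$
Complex conjugation acts on the functions $\varphi_j$ by the permutation $\xi\mapsto-\xi$, so $P$ and $K$ are real and symmetric. Call a pair $(y,y')$ {\it separated} if $|\langle y,y'\rangle|\leq1/2$, and set
$$ P_0=\iint_{\text{not separated}}K(y,y')\,y\otimes y'\,d\mu\,d\mu,\qquad\omega(x)=\iint_{\text{separated}}K(y,y')\langle x,y\rangle\langle x,y'\rangle\,d\mu\,d\mu. $$
For each $y$, the points $y'$ that are not separated from $y$ have measure at most $12/n$. From $2|\langle v,y\rangle\langle v,y'\rangle|\leq\langle v,y\rangle^2+\langle v,y'\rangle^2$ and (\ref{eq_frame}) we obtain
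\begin{equation}\label{eq_P0}
\|P_0\|\leq\frac{36}{n^2}\,\sup|K|\lesssim\kappa^{k-1}.
\end{equation}
The separated pairs obey the variance bound that would hold if the vectors $By$ were independent.

\begin{lemma}\label{lem_far}
For every $x\in\Omega$ we have $\EE\,\omega(x)^2\lesssim\kappa^{k-2}/n$.
\end{lemma}

\begin{proof}
We may assume that there are high indices, so that $t\geq15/16$. Consider the quadruples $\sigma=(y,y',j,j')$, where $(y,y')$ is separated and $j,j'$ are high indices, active at $y$ and $y'$ respectively. Let $\nu$ be the product of $\mu\otimes\mu$ and the counting measure on this set. Then
$$ \omega(x)=\int A_\sigma\,e^{i\langle\Xi_\sigma,B\rangle}d\nu(\sigma),\qquad\Xi_\sigma=a\xi\otimes y-a'\xi'\otimes y', $$
with non-random coefficients $|A_\sigma|\leq4|L_{jj'}\langle x,y\rangle\langle x,y'\rangle|$. Each row of $L$ has norm at most $1/\tau$. By (\ref{eq_frame}), $\int|A_\sigma|^2d\nu\lesssim m/(\tau n)^2$. Therefore
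$$ \EE\,\omega(x)^2=\iint A_\sigma\overline{A_{\tilde\sigma}}\,e^{-t|\Xi_\sigma-\Xi_{\tilde\sigma}|^2/2}\,d\nu\,d\nu\lesssim\frac m{\tau^2n^2}\,\sup_{\tilde\sigma}\int e^{-t|\Xi_\sigma-\Xi_{\tilde\sigma}|^2/2}d\nu(\sigma). $$
As $m/(\tau^2n^4)\leq\kappa^{k-2}/n$, it suffices to show that the supremum is $\lesssim n^{-2}$.

Fix $\tilde\sigma$. The quadruples with $|\Xi_\sigma-\Xi_{\tilde\sigma}|>\ell$ contribute a negligible amount, so we only need to bound the measure of the others. For a separated pair and arbitrary $\xi,\xi'\in\RR^k$,
\begin{equation}\label{eq_sep}
|a\xi\otimes y-a'\xi'\otimes y'|^2\geq\tfrac12\big(|a\xi|^2+|a'\xi'|^2\big).
\end{equation}
Hence for a given pair $(y,y')$, the number of pairs $(j,j')$ with $|\Xi_\sigma-\Xi_{\tilde\sigma}|\leq\ell$ is $\lesssim1$. It remains to show that the pairs $(y,y')$ for which there is at least one such $(j,j')$ have measure at most $C/n^2$.

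Let $E$ be the plane spanned by the two points of $\tilde\sigma$; it contains the rows of $\Xi_{\tilde\sigma}$. Suppose that $|\Xi_\sigma-\Xi_{\tilde\sigma}|\leq\ell$, so that $|\Xi_\sigma\proj_{E^\perp}|\leq\ell$. By (\ref{eq_sep}), $|\Xi_\sigma|\geq4\ell$. If both $|\proj_Ey|$ and $|\proj_Ey'|$ were at most $1/4$, then (\ref{eq_sep}) would give $|\Xi_\sigma\proj_E|\leq|\Xi_\sigma|/2$, a contradiction. So one of the two points, say $y$, satisfies $|\proj_Ey|>1/4$. With $F=E+\RR y$,
$$ 4\ell\,|\proj_{F^\perp}y'|\leq|\Xi_\sigma\proj_{F^\perp}|\leq\ell, $$
and hence $|\proj_Fy'|\geq1/2$. By (\ref{eq_dual}), $y$ is confined to a set of measure at most $C/n$, and given $y$, so is $y'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_cov}]
Define
$$ S=S_t=\Id-\frac{P-P_0}{\max\{1,\|P-P_0\|\}}. $$
This is a Borel function of $(t,B_t)$, and $0\leq S\leq2\,\Id$.

(i) Suppose that the event in (\ref{eq_tau}) occurs. Then $\Delta=L^{-1}-\Sigma$ satisfies $0\leq\Delta\leq2\tau\,\Id$. In particular $\|P\|=\|L^{1/2}\Sigma L^{1/2}\|\leq1$, and so
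$$ S\leq\max\{1,\|P-P_0\|\}\cdot S\leq\Id-P+2\|P_0\|\,\Id. $$
Also $J^*(\Id-P)J=\Sigma-\Sigma L\Sigma=\Delta-\Delta L\Delta\leq2\tau\,\Id$. By (\ref{eq_J}) and (\ref{eq_P0}), w.h.p.
$$ \langle SJ\gamma,J\gamma\rangle\leq\big(2\tau+6\beta\|P_0\|/n\big)|\gamma|^2\lesssim\kappa|\gamma|^2/n\qquad\text{for all }\gamma. $$
For the vector $\gamma$ of Lemma \ref{lem_approx}, this is $\lesssim\kappa s/n=\delta/n$. W.h.p.\ $|Bx|\leq\ell$ for all $x\in\Omega$, and then $|V_\alpha(t,B)-J\gamma|\leq C/n$. This proves (i).

(ii) We have $\langle Px,x\rangle=\langle L\zeta(x),\zeta(x)\rangle$, and the pairs of high indices contribute $\omega(x)+\langle P_0x,x\rangle$ to this. So we may take
$$ e_1(x)=|\omega(x)|+2|\zeta_l(x)|\,|\zeta_h(x)|/\tau,\qquad e_2(x)=|\zeta_l(x)|^2/\tau. $$
By Lemmas \ref{lem_zeta} and \ref{lem_far}, and since $k\geq3$,
$$ \EE\int e_1^2\,d\mu\lesssim\frac{\kappa^{k-2}}n+\frac m{\tau^2n^4}\lesssim\frac\kappa n=\frac{\delta}{ns},\qquad\EE\int e_2\,d\mu\lesssim\frac1{\tau n^2}\leq\frac1{n\delta}. $$

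(iii) Note that $|Px|^2\leq\|P\|\langle Px,x\rangle$, and that $\|P\|\lesssim\max\{1,\|P-P_0\|\}$ by (\ref{eq_P0}). Hence
$$ |(S^{1/2}-\Id)x|^2\leq|(S-\Id)x|^2\lesssim\frac{|\zeta(x)|^2}{\tau}+\|P_0\|^2\prec\kappa^{k-1}+\frac{\lambda_t(x)}{n\delta}, $$
where we used (\ref{eq_zeta}) and (\ref{eq_P0}). As $k\geq3$, we have $\kappa^{k-1}\leq\delta^2/s^2$ and $1/(n\delta)\leq\delta^2$.
\end{proof}

\section{Proof of the main proposition}\label{sec_proof}

Let $G$ be a standard Gaussian $k\times n$ matrix, independent of $(B_t)$. Define
$$ T_t=\int_0^tdB_{t'}\,S_{t'}^{1/2}\quad(0\leq t\leq t_*),\qquad T=T_{t_*}+\delta G. $$
We show that $T$ satisfies the conclusion of Proposition \ref{prop_main} with positive probability. The first step is to compare $T_t$ with $B_t$. Let $\psi(u)=e^{-u^2/4}$.

\begin{lemma}\label{lem_close}
For each $t\leq t_*$, w.h.p., for all $\alpha\in\cA$,
$$ \int\big|\psi(u_\alpha(t,x,T_tx))-\psi(u_\alpha(t,x,B_tx))\big|^2d\mu\lesssim\delta,\qquad\int\psi(u_\alpha(t,x,T_tx))^2\,d\mu\lesssim s. $$
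\end{lemma}

\begin{proof}
By Proposition \ref{prop_cov}(iii) and the Burkholder--Davis--Gundy inequality,
$$ |T_tx-B_tx|^2\prec\delta^2\left(1+\int_0^{t_*}\lambda_{t'}(x)\,dt'\right). $$
Thus there are non-random numbers $w_x$, with $\int w_x^2\,d\mu\lesssim\delta^2$, such that w.h.p.\ $|T_tx-B_tx|\leq w_x$ for all $x\in\Omega$. On this event, the first integrand is bounded, up to a negligible term, by
$$ \min\{1,w_x^2/s^2\}\cdot1_{\{|\langle\theta,B_tx\rangle-b/r_x|\leq\ell s+w_x\}}. $$
The indicator has expectation $\lesssim s+w_x$. This is trivial for $t<1/2$, and for $t\geq1/2$ it holds because $\langle\theta,B_tx\rangle$ has a bounded density. The expectation of the last display is therefore $\lesssim w_x^2/s$, whose integral is $\lesssim\delta^2/s\leq\delta$. Lemma \ref{lem_BL} with $u=\ell^2$, and a union bound over $\cA$, prove the first assertion. In the same way $\int\psi(u_\alpha(t,x,B_tx))^2d\mu\lesssim s$ w.h.p., and the second assertion follows.
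\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
For $\alpha=(\theta,b)\in\cA$ set
$$ U_\alpha(t)=\int\Phi\big(u_\alpha(t,x,T_tx)\big)\,d\mu(x),\qquad\text{so that}\qquad U_\alpha(0)=\PP(|X|\Gamma_1>b). $$
The quadratic variation of $\langle\theta,T_tx\rangle$ grows at rate $\langle S_tx,x\rangle$. By It\^o's formula,
\begin{equation}\label{eq_ito}
dU_\alpha=\frac1s\big\langle\theta,\,dB_t\,S_t^{1/2}V_\alpha(t,T_t)\big\rangle+\frac{dt}{2s^2}\int\Phi''\big(u_\alpha(t,x,T_tx)\big)\big(\langle S_tx,x\rangle-1\big)\,d\mu(x).
\end{equation}
We will use that $\int_0^{t_*}s^{-2}dt\leq\ell$. The quantities in Lemma \ref{lem_close} and in Proposition \ref{prop_cov}(i) are surely bounded by a constant, so the bounds there also hold for the expectation of the maximum over $\alpha$.

Consider the martingale term. Since $\Phi'$ is a constant multiple of $\psi^2$, Lemma \ref{lem_close} and (\ref{eq_dual}) show that $\EE\max_\alpha|V_\alpha(t,T_t)-V_\alpha(t,B_t)|^2\lesssim\delta/n$. Together with Proposition \ref{prop_cov}(i), this gives $\EE Q\lesssim\delta/n$ for
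$$ Q=\int_0^{t_*}\max_{\alpha\in\cA}\,\langle S_tV_\alpha(t,T_t),V_\alpha(t,T_t)\rangle\,\frac{dt}{s^2}. $$
The variable $Q$ bounds the quadratic variation of each of the martingales in (\ref{eq_ito}). For $v>0$, the probability that $Q\leq v$ and that a given one of them exceeds $\ell\sqrt v$ in absolute value is at most $2e^{-\ell^2/2}$. Hence with probability at least $0.9$, all the martingale terms are $\lesssim\sqrt{\delta/n}$.

Consider the drift. Since $|\Phi''|\leq C\psi$, the Cauchy--Schwarz inequality, Lemma \ref{lem_close} and Proposition \ref{prop_cov}(ii) yield
$$ \EE\max_{\alpha\in\cA}\left|\int\Phi''(u_\alpha)\big(\langle S_tx,x\rangle-1\big)d\mu\right|\lesssim\sqrt s\cdot\sqrt{\frac\delta{ns}}+\frac1{n\delta}\leq2\sqrt{\frac\delta n}. $$
The last step uses $n\delta^3\geq1$. By Markov's inequality, with probability at least $0.8$,
\begin{equation}\label{eq_U}
\max_{\alpha\in\cA}|U_\alpha(t_*)-U_\alpha(0)|\lesssim\sqrt{\delta/n}.
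\end{equation}

Now condition on $T_{t_*}$. As $s(t_*)=\delta$, the indicator of $\{\langle\theta,Tx\rangle>b/r_x\}$ has conditional mean $\Phi(u_\alpha)$ and conditional variance at most $C\psi(u_\alpha)^2$, where $u_\alpha=u_\alpha(t_*,x,T_{t_*}x)$. By Lemmas \ref{lem_BL} and \ref{lem_close}, w.h.p., for all $\alpha\in\cA$,
\begin{equation}\label{eq_last}
\big|\mu\big(\langle\theta,Tx\rangle>b/r_x\big)-U_\alpha(t_*)\big|\lesssim\sqrt{\delta/n},\qquad\mu\big(|\langle\theta,Tx\rangle-b/r_x|\leq n^{-2}\big)\lesssim1/n.
\end{equation}
For the second bound we used that the conditional density of $\langle\theta,Tx\rangle$ is at most $1/\delta$. Finally, $\EE|Tx|^2\leq C$, so with probability at least $0.9$ we have $\mu(|Tx|>n)\leq C/n^2$.

Fix an outcome for which this bound, (\ref{eq_U}) and (\ref{eq_last}) all hold. Then the probabilities of $\{\langle\theta,TX\rangle>b\}$ and of $\{|X|\Gamma_1>b\}$ differ by $\lesssim\sqrt{\delta/n}$ for all $(\theta,b)\in\cA$. Moving $\theta$ by at most $n^{-3}$ changes $\langle\theta,Tx\rangle$ by at most $n^{-2}$ when $|Tx|\leq n$. By the second bound in (\ref{eq_last}), the estimate extends to all $\theta\in S^{k-1}$. By monotonicity it extends to all $b\in\RR$, with an additional error of $1/n$. Since $\sqrt{\delta/n}=n^{-1/2-1/(2k)}$, the proof is complete.
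\end{proof}

\section{Change of position and optimality}\label{sec_final}

We use the following consequence of \cite[Lemmas 6.1 and 6.3]{K17}. Let $d\geq1$, and let $X$ be a random vector in a finite-dimensional space with $\PP(X=0)=0$ and $\PP(X\in E)<\dim(E)/d$ for all subspaces $E\neq\{0\}$. Then there is a linear map $A$ into $\RR^n$, where $n=\lceil d\rceil$, such that $\PP(AX=0)=0$ and $AX$ satisfies (\ref{eq_iso}).

\begin{proof}[Proof of Theorems \ref{thm_general} and \ref{thm_main}]
Apply this with $d=D/2$, and then apply Proposition \ref{prop_main} to $AX$. This proves Theorem \ref{thm_general}, with $R=|AX|$.

A random vector with a density in $\RR^n$ satisfies the hypothesis with $D=n$. If $d_K(TX,R\Gamma)<1/2$ then $T$ has rank $k$, since $R\Gamma$ gives mass $1/2$ to every open half-space whose boundary contains the origin. The finitely many dimensions $n$ in which the bound is at least $1/2$ are covered by enlarging $C$.
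\end{proof}

The lower bound combines a counting argument with the energy method from discrepancy theory, which goes back to Alexander \cite{Al}; see also \cite{Mat}.

\begin{proof}[Proof of Theorem \ref{thm_lower}]
The distance $d_K(TX,-TX)$ does not change when $T$ is composed with an invertible map of $\RR^k$. So we only consider matrices $T$ with orthonormal rows. Let $N=\lceil20kn\log n\rceil$ and $\eta=(c_0/N)^{1/k}$, and let $x_1,\dots,x_N$ be independent standard Gaussian vectors in $\RR^n$.

For a fixed $T$, the points $z_i=Tx_i$ are independent standard Gaussians in $\RR^k$. Call $i$ {\it bad} if $|z_i|\notin[\eta,C_0]$, or if $|z_i\pm z_j|<2\eta$ for some $j<i$ and some sign. For $c_0$ small and $C_0$ large, the conditional probability that $i$ is bad, given the earlier points, is at most $(2e)^{-20}$. So the probability that at least $N/20$ indices are bad is at most $2^N(2e)^{-N}=e^{-N}$. The matrices with orthonormal rows have an $n^{-5}$-net in the operator norm, of size at most $(3n^5)^{kn}\leq e^{N/2}$. We may therefore fix $x_1,\dots,x_N$, all of norm at most $n$, such that every matrix in the net has fewer than $N/20$ bad indices. Let $X$ be obtained by choosing an index $i$ uniformly, and then a uniform point in the ball of radius $n^{-4}$ around $x_i$.

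Given $T$, take $T_0$ in the net with $\|T-T_0\|\leq n^{-5}$, and set $z_i=T_0x_i$. Then $TX$ is within $2n^{-4}$ of $z_i$, where $i$ is the chosen index. Let $\cG$ be the set of indices that are not bad for $T_0$. For $z\in\RR^k$ put $\pi(z)=(z,1)/|(z,1)|\in S^k$. The map $\pi$ is bi-Lipschitz on the ball of radius $C_0$, and maps this ball away from the equator. Hence the $4\,\#(\cG)$ points $\pm\pi(\pm z_i)$, for $i\in\cG$, are $c_1\eta$-separated.

Let $p$ be an odd integer in $[C_1\eta^{-2},2C_1\eta^{-2}]$, and define
$$ g(u)=\sum_{i\in\cG}\langle\pi(z_i),u\rangle^p\qquad(u\in S^k). $$
For each $u$, at most one index $i\in\cG$ has $\min_\pm|u\pm\pi(z_i)|<c_1\eta/2$. Since $|\langle w,u\rangle|\leq\exp(-\min_\pm|u\pm w|^2/2)$ for unit vectors, the other indices contribute, in absolute value, at most
$$ C\sum_{q\geq1}q^k\exp(-p\,c_1^2\eta^2q^2/8)\leq0.05, $$
provided that $C_1$ is large. Thus $|g|\leq1.05$ everywhere, while $g(\pi(z_i))\geq0.95$ and $|g(\pi(-z_i))|\leq0.05$ for $i\in\cG$. The Lipschitz constant of $g\circ\pi$ is at most $Np\leq CN^3=o(n^4)$. With $Y=\pi(TX)$ and $Y'=\pi(-TX)$, we obtain for large $n$
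$$ \EE g(Y)-\EE g(Y')\geq0.95\cdot0.9-0.05\cdot2.1-o(1)\geq1/2. $$
Now $g(u)=\langle W,u^{\otimes p}\rangle$ for the tensor $W=\sum_{i\in\cG}\pi(z_i)^{\otimes p}$, and $|W|^2=\sum_{i\in\cG}g(\pi(z_i))\leq1.05N$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq_tensor}
|\EE Y^{\otimes p}-\EE Y'^{\otimes p}|^2\geq\frac1{5N}.
\end{equation}

For $\Theta$ uniform on $S^k$ we have $\EE\,{\rm sgn}\langle\Theta,u\rangle\,{\rm sgn}\langle\Theta,w\rangle=\frac2\pi\arcsin\langle u,w\rangle$. Moreover $\arcsin x=\sum_{p\text{ odd}}a_px^p$ with $a_p\geq cp^{-3/2}$. The sets $\{z\,;\,\langle\Theta,\pi(z)\rangle>0\}$ are almost surely half-spaces in $\RR^k$. Therefore, by (\ref{eq_tensor}),
\begin{align*}
4\,d_K(TX,-TX)^2&\geq\EE_\Theta\big(\EE_X\,{\rm sgn}\langle\Theta,Y\rangle-\EE_X\,{\rm sgn}\langle\Theta,Y'\rangle\big)^2\\
&=\frac2\pi\sum_{p\text{ odd}}a_p\,|\EE Y^{\otimes p}-\EE Y'^{\otimes p}|^2\geq\frac{c\,\eta}N.
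\end{align*}
As $\eta/N=c\,N^{-1-1/k}$, the theorem follows.
\end{proof}

\begin{remark}{\rm
The proof of the upper bound requires $k\geq3$. For $k=2$, passing to a marginal in Theorem \ref{thm_main} gives the exponent $2/3$, while Theorem \ref{thm_lower} excludes exponents larger than $3/4$. We have not closed this gap, and we have not tried to determine the correct power of the logarithm.
}\end{remark}

\end{document}
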